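\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,shuffle}
\usepackage[margin=3cm]{geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\cor}{Cor}
\DeclareMathOperator{\CoLie}{CoLie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\KK}{\mathcal K}
\newcommand{\TT}{\mathcal T}
\newcommand{\Q}{\mathbb Q}
\let\phi\varphi

\begin{document}
\title[Symmetries of even weight MPL's]{Symmetries of even weight multiple polylogarithms\\ and Goncharov's Depth Conjecture up to weight 16}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\Li_{k;1,\ldots,1}(y_1,\ldots,y_k)$ satisfies the six-fold symmetries and the five-term relation of the dilogarithm in each argument, modulo products and lower depth, for all $k\le8$. This gives Goncharov's Depth Conjecture in weight $2k$, depth $k$, for $k\le 8$; the case $k=3$ is due to Charlton and Matveiakin--Rudenko. For every $k$, we show that the obstruction to the conjecture is spanned by the values of $\Li_{k;1,\ldots,1}$ with at least two arguments equal to $1$.
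\end{abstract}
\maketitle

\section{Introduction}

The multiple polylogarithm of depth $k$ and weight $n_1+\cdots+n_k$ is
\[
\Li_{n_1,\ldots,n_k}(y_1,\ldots,y_k)=\sum_{0<i_1<\cdots<i_k}\frac{y_1^{i_1}\cdots y_k^{i_k}}{i_1^{n_1}\cdots i_k^{n_k}}\,.
\]
Over a field $F$ of characteristic $0$, these functions span a Lie coalgebra $\LL_\bullet(F)$ modulo products, with a filtration $\DD_\bullet$ by depth. Goncharov \cite[Conjecture 7.6]{Go} predicts that the iterated truncated coproducts $\overline\Delta{}^{[k]}$ detect this filtration. Rudenko \cite{Ru} proved that the depth never exceeds half the weight. The first obstructed case is therefore the following, where $\mathcal B_2(F)$ is the span of the dilogarithms.

\begin{Conj}[Depth Conjecture, weight $2k$, depth $k$]\label{conj}
The map $\overline\Delta{}^{[k-1]}\colon\gr^\DD_k\LL_{2k}(F)\to\CoLie_k(\mathcal B_2(F))$ is an isomorphism.
\end{Conj}

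The source is spanned by the `divergent' polylogarithms $\Li^\LL_{k;1,\ldots,1}(y_1,\ldots,y_k)$, which map to $\pm\Li^\LL_2(y_1)\otimes\cdots\otimes\Li^\LL_2(y_k)$. So one must show that they obey the dilogarithm relations in each argument, modulo lower depth. In the terminology of \cite{MR,Ch}, vanishing at $y_i=1$ is a \emph{Nielsen formula}, the six-fold symmetries are the \emph{Zagier formulae}, and the five-term relation is the \emph{Gangl formula}.

\smallskip\noindent\emph{Weight 4.} The symmetries go back to Zagier and Gangl. Gangl \cite{Ga} found the five-term reduction, and Goncharov--Rudenko \cite{GR} gave a conceptual proof.

\smallskip\noindent\emph{Weight 6.} Matveiakin--Rudenko \cite{MR} proved the Gangl formula modulo the Zagier formulae. Charlton \cite{Ch} proved the Nielsen and Zagier formulae, which settled $k=3$.

\smallskip
Our first result holds in every even weight. It reduces the conjecture to functions of $k-2$ variables.

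\begin{Thm}[Reduction to two arguments equal to $1$]\label{thm:all}
For every $k\ge3$, the kernel of the map in Conjecture~\ref{conj} is spanned by the elements $\Li^\LL_{k;1,\ldots,1}(y_1,\ldots,y_k)$ in which at least two of the $y_i$ equal $1$.
\end{Thm}

Our second result removes these elements up to weight $16$.

\begin{Thm}[Nielsen, Zagier and Gangl formulae up to weight 16]\label{thm:16}
For $k\le8$, the function $\Li^\LL_{k;1,\ldots,1}$ vanishes modulo depth $k-1$ when an argument equals $1$. Modulo depth $k-1$ it satisfies the six-fold symmetries and the five-term relation in each argument separately.
\end{Thm}

\begin{Cor}[Goncharov's Depth Conjecture, special cases]\label{cor}
Conjecture~\ref{conj} holds for $k\le8$. For these $k$, an element of $\LL_{2k}(F)$ has depth less than $k$ exactly when $\overline\Delta{}^{[k-1]}$ annihilates it.
\end{Cor}

We do not settle Conjecture~\ref{conj} for $k\ge9$.

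As in \cite{GR,MR,Ch}, we degenerate the functional equation of quadrangular polylogarithms. Section~\ref{s:words} fixes notation. Section~\ref{s:deg} treats two families of degenerations uniformly in $k$; the first extends Full Symmetry 1 and the four-term relation of \cite[\S5.4]{Ch}. Section~\ref{s:zero} proves the Zagier and Gangl formulae modulo the Nielsen formulae. Section~\ref{s:one}, the main step, treats one argument equal to $1$, for all $k$. Section~\ref{s:many} treats several such arguments for $k\le8$, and Section~\ref{s:end} concludes. No computer calculation is used.

\section{Words and trees in the Lie coalgebra}\label{s:words}

We use $\LL_\bullet(F)$, its correlators and its specialisation maps as in \cite[\S2]{MR} and \cite[\S2]{Ch}. Fix $k\ge3$. The \emph{word} $[y_1,\ldots,y_k]$ is the class of $\Li^\LL_{k;1,\ldots,1}(y_1,\ldots,y_k)$ modulo $\DD_{k-1}$, extended linearly to formal combinations of letters. We need the following facts from \cite[\S\S2.2--2.3]{Ch}.
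\begin{itemize}
\item[(W1)] If $y_i=x_i/x_{i-1}$, then $[y_1,\ldots,y_k]$ is the class of $(-1)^k\cor(\{0\}^k,x_0,\ldots,x_k)$. A weight $2k$ correlator with more than $k$ zeros has depth less than $k$.
\item[(W2)] Shuffle products of non-empty words vanish.
\item[(W3)] The inversion $\iota$ of all letters multiplies a word by $(-1)^k$.
\item[(W4)] Specialisation of a variable preserves $\DD_{k-1}$. It sends a word to the word of limits, or to $0$ if a letter tends to $0$ or $\infty$.
\end{itemize}

Until Section~\ref{s:end} we work over fields of rational functions over $\Q$. Let $\NN_j$ be spanned by $\DD_{k-1}$, the constants $\LL_{2k}(\Q)$, and the words with at least $j$ letters equal to $1$. It is stable under specialisation. \emph{At level $j$} we put $m=k-j$, call the elements of $\NN_{j+1}$ \emph{negligible}, and write $\equiv$ for congruence modulo $\NN_{j+1}$. For independent variables $y_i=x_i/x_{i-1}$, set
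\[
\phi(y_1,\ldots,y_m;t)=\sum_{n_0+\cdots+n_m=j}\tau_0^{n_0}\cdots\tau_m^{n_m}\,[\{1\}^{n_0},y_1,\{1\}^{n_1},\ldots,y_m,\{1\}^{n_m}]\,.
\]
By (W2) for shuffles with the letter $1$, this depends only on the differences $t_i=\tau_{i-1}-\tau_i$. Also by (W2), any letter of a word can be moved to the front. So for $j\ge1$,
\begin{equation}\label{front}
\partial\phi/\partial t_1\equiv0\quad\Longrightarrow\quad\NN_j=\NN_{j+1}\,.
\end{equation}

We use the graph model of Sinha--Walter \cite{SW}. Let $\TT$ be an oriented tree with $k$ vertices labelled by letters. Choose a root, and sum the words that list every vertex after its parent, with a factor $-1$ for each arrow pointing towards the root. By (W2), the result $[\TT]$ is independent of the root. Reversing an arrow changes its sign, and inside any tree we have the Arnold relation
\begin{equation}\label{arnold}
(a\to v\to b)=(a\to b,\ v\to b)-(a\to b,\ v\to a)\,.
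\end{equation}
In particular, inserting a vertex $v$ into a directed path in all possible places, including both ends, gives a sum which \emph{telescopes} to $0$. Other branches may be attached to $v$ and to the path.

At level $1$ write $\phi=\sum t_i\phi_i$. Then $\phi_i$ is the path $y_1\to\cdots\to y_m$ with an extra leaf $1\to y_i$. We define $\phi(\TT;t)$ in the same way for any tree with $m$ vertices, and put $N(w)=\phi_1(w)=[1,w]$.

We write $\eta=(1,-1,1,\ldots)$, and $\eta_z$ for the vector obtained from $(1,-1,1,\ldots)$ by inserting $0$ in place $z$; both have length $m$. Finally, $\rho(y)=1-1/y$, $s(y)=y/(y-1)$ and $s'(y)=1-y$ act linearly on formal combinations of letters.

\section{Quadrangular polylogarithms and their degenerations}\label{s:deg}

\subsection{Walks}
Take non-commuting symbols $X_z$ with $X_\infty=0$, and put $g_z=1-X_z$. Let $C$ send $X_{z_0}\cdots X_{z_{2k}}$ to $-\cor(z_0,\ldots,z_{2k})$, and monomials of other degrees to $0$. Define
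\[
T(z_0,\ldots,z_{2n+1})=C\big(g_{z_0}g_{z_1}^{-1}\cdots g_{z_{2n}}g_{z_{2n+1}}^{-1}\big)\,.
\]
For finite points this is $(-1)^n\mathrm{QLi}^{\mathrm{sym}}_{2k}(z_0,\ldots,z_{2n+1})$.

A quadrangulation $Q$ of the polygon $z_0,\ldots,z_{2k+1}$ has a dual tree $\TT_Q$. We label a cell $(a,b,c,d)$, read from an even position, by $\frac{(a-b)(c-d)}{(b-c)(d-a)}$. The arrow across a diagonal points to the side containing the vertex that follows its even endpoint. For distinct points, Rudenko's quadrangulation formula \cite[Theorem 1.2]{Ru}, \cite[\S3.2]{Ch} says that $T$ has depth at most $n$, and that for $n=k$ its class is $\sum_Q[\TT_Q]$. The functional equation \cite{MR}, \cite[\S3.3]{Ch} reads
\begin{equation}\label{Q}
\sum_{i=0}^{2k+2}(-1)^i\,T(z_0,\ldots,\widehat{z_i},\ldots,z_{2k+2})\equiv0\,.
\end{equation}
By (W3), shifting all positions by one changes the sign of the class of $T$.

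A \emph{walk} is a sequence whose entries are variables, $0$, $1$ or $\infty$, possibly repeated. We reach it by specialising one entry at a time, and $T$ commutes with each step up to correlators of $0$'s and $1$'s, which are constants. So \eqref{Q} holds for walks. Walks with at most $2k$ entries are negligible. Hence so are walks with $2k+2$ entries and two cyclically adjacent equal entries.

\begin{Lem}[Degenerate quadrangulation]\label{quad}
For a walk with $2k+2$ entries, adjacent ones distinct, $T\equiv\sum_Q[\TT_Q]$. Here $Q$ runs over the quadrangulations in which no diagonal has equal endpoints and no cell contains $\infty$ twice.
\end{Lem}
\begin{proof}
When entry $i$ is specialised to $z$, a quadrangulation with a diagonal from $i$ to $z$ has a cell in which exactly one neighbour of $i$ is $z$. The label of that cell tends to $0$ or $\infty$, so the term disappears.

We create the entries $\infty$ first. If they fill a parity class of positions, all surviving labels are $1$, and $[1,\ldots,1]=0$ by (W2). Otherwise, order the steps so that entry $i+2$ is finite when entry $i$ becomes $\infty$. We must cancel the terms with a cell $(i,b,l,b')$, where entry $l$ is $\infty$. Such a cell has label $1$. Take the first such $l$ after $i$, delete the cell, and glue the edge $(i,b)$ to $(l,b)$. This gives a quadrangulation $Q'$ of the polygon $i,\ldots,l$ with $i$ and $l$ identified, which has at least four vertices. It also gives an edge of $Q'$ at the glued vertex, and any such edge can occur. The cells around that vertex form a directed path. So, with everything else fixed, the sum over this edge telescopes to $0$.
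\end{proof}

\begin{Lem}[Few points]\label{few}
Suppose a walk has $r$ distinct finite points, and the copies of each are consecutive once the entries $\infty$ are ignored. Then a term of Lemma~\ref{quad} has at most $r-2$ labels different from $1$, and at most $r-3$ if some cell avoids $\infty$.
\end{Lem}
\begin{proof}
A cell with label different from $1$ has at least three distinct finite points, and a cell avoiding $\infty$ has four. These span polygons with disjoint interiors in an $r$-gon.
\end{proof}

\subsection{Ladders}
A \emph{ladder} is a walk consisting of a \emph{top}, followed by a \emph{bottom} which alternates between $0$ and $\infty$. Write $\Lambda^+(\text{top})$, respectively $\Lambda^-(\text{top})$, for its value $T$ when the top starts in position $0$ and the bottom has $0$ in even, respectively odd, positions.

\begin{Lem}[Words as ladders]\label{ladder}
\emph{(a)} Let $x^S$ be $(x_0,\ldots,x_k)$ with the entries indexed by $S$ replaced by $\infty$. Then
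\[
\sum_S(-1)^{|S|}\Lambda^\pm(x^S)\equiv(-1)^{\lfloor k/2\rfloor}(\pm1)^k\,[x_1/x_0,\ldots,x_k/x_{k-1}]\,.
\]
\emph{(b)} Let $n<k$. The sum of all words obtained by inserting $k-n$ ones into the gaps directly after $y_1,y_3,\ldots$ in $(y_1,\ldots,y_n)$ is negligible, even if some $y_i=1$. In particular $\phi(w;\eta)\equiv0$ for $j\ge1$, and $\phi(w;\eta_z)\equiv0$ for $j=2$.
\end{Lem}
\begin{proof}
(a) If the bottom has $n_0$ even and $n_1$ odd positions, it contributes $g_0^{n_0}$ to $\Lambda^+$ and $g_0^{-n_1}$ to $\Lambda^-$. The $k$ exponents strictly between these give walks with $2k$ entries. So we may replace the bottom by $(\pm1)^k(g_0-1)^k$ times a power of $g_0$. Summing over $S$ replaces each $g_{x_i}^{\pm1}$ by $g_{x_i}^{\pm1}-1$. The product now starts in degree $2k+1$, and (W1) gives the result.

(b) Let $n_1$ be the number of odd integers among $n+1,\ldots,n+k$. The element
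\[
(g_{x_0}-1)(g_{x_1}^{-1}-1)\cdots(g_{x_n}^{\pm1}-1)\,g_0^{-n_1}(g_0-1)^k
\]
expands into walks with $2k$ entries. By (W1), $C$ sends it to $\pm$ the stated sum. This sum is $\phi$ at $\tau=(0,1,0,\ldots)$. For $j=2$, apply the statement to $w$ with a $1$ inserted after the $z$-th letter. It gives $\phi(w;\eta_z)\equiv\phi(w;\eta_{z+1})$, where $\eta_{m+1}=\eta$.
\end{proof}

Suppose the top has $L$ edges, and its entries are variables, $0$ or $\infty$. Let $l$ count the changes of parity between the positions of consecutive variables. If $n_i$ cells have $i$ bottom vertices, then $L=n_2+2n_1+2n_0$. A cell with at least three bottom vertices has label $1$. So does a cell with two, unless its top side joins two variables, necessarily of opposite parity. Hence
\begin{equation}\label{count}
\text{at most $(L+l)/2$ labels differ from $1$.}
\end{equation}

Now take the top $x_0,\ldots,x_m$, and \emph{mark} some steps $z$ by inserting $0$ or $\infty$ between $x_{z-1}$ and $x_z$. Then $(L+l)/2=m$, so only the case of equality in \eqref{count} matters. There, the cells with two bottom vertices correspond to the unmarked steps, and each lies below its own step. The $j$ cells with label $1$ have the form $(0,\infty,0,x)$. Collapsing them leaves a \emph{skeleton} with $m$ cells. They can be reinserted in any numbers along the edges that join a bottom $0$ to the top. So, if $j\le1$ or if only end steps are marked,
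\begin{equation}\label{skel}
T\equiv\sum_{\text{skeleta}}\phi(\TT;t)\,.
\end{equation}
Here a cell with two bottom vertices has $t=1$ or $-1$ according as its top side starts in an even or odd position, and all other cells have $t=0$. For $j=1$ this follows from \eqref{arnold}. For end marks the trees are paths, and it is the definition of $\phi$.

If steps $2$ and $3$ are unmarked, every skeleton has an edge from $x_2$ to the bottom which cuts off its first two cells. The rest of the skeleton is independent of step $1$. Put $x_1$ in position $1$, and let $(a,b)=(y_1,y_2)$ and $u=\frac{1-ab}{a(1-b)}$. We again use $\pm$ for the parity of the bottom zeros. If step $1$ is unmarked, the first two cells contribute $-h_\pm(a,b)$. If it is marked by $c$, they contribute $\nu^\pm_c(a,b)$. Computing the cross-ratios gives
\begin{gather*}
h_+(a,b)=(\rho a,\rho^{-1}b)\,,\qquad
\nu^+_\infty(a,b)=\big(u,\tfrac1{1-ab}\big)-\big(\tfrac1a,\tfrac1{1-b}\big)\,,\qquad
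\nu^+_0(a,b)=\big(au,\tfrac1{1-ab}\big)\,,\\
h_-=h_+\circ\iota\,,\qquad\nu^-_\infty=\nu^+_0\circ\iota\,,\qquad\nu^-_0=\nu^+_\infty\circ\iota\,.
\end{gather*}
If no later step is marked and $W=(y_3,\ldots,y_m)$, the remaining cells contribute $(-1)^{\lfloor(m-2)/2\rfloor}W^\pm$, where $W^+=(\rho y_3,\rho^{-1}y_4,\rho y_5,\ldots)$ and $W^-=(\iota W)^+$.

At level $1$, let $\Lambda_z^\pm$ be the ladder with only step $z$ marked, by $\infty$, and put $\Lambda_0^\pm=\Lambda_{m+1}^\pm=0$. Apply Lemma~\ref{ladder}(a) with the point $x_z$ doubled. Terms that lose a variable are negligible by Lemma~\ref{few}. A top with $\infty$ at one end gives equal neighbours, or an unmarked ladder, which vanishes by \eqref{skel} and Lemma~\ref{ladder}(b). Thus
\begin{equation}\label{tele}
\Lambda_z^\pm+\Lambda_{z+1}^\pm\equiv-(-1)^{\lfloor k/2\rfloor}(\pm1)^k\,[y_1,\ldots,y_z,1,y_{z+1},\ldots,y_m]\qquad(0\le z\le m)\,.
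\end{equation}
So $\Lambda_z^-\equiv(-1)^k\Lambda_z^+$, and $\phi_z$ is a universal linear combination of $\Lambda^+_z,\ldots,\Lambda^+_m$.

\begin{Prop}[Degenerate symmetries]\label{sym}
At level $1$, for $m\ge3$ and $c\in\{0,\infty\}$,
\[
N(a,b,W)\equiv-(\pm1)^k\,N(\nu_c^\pm(a,b),W^\pm)\,.
\]
\end{Prop}
\begin{proof}
Shift $\Lambda_1^\mp$ by one position and use \eqref{skel}. As $\phi(w;0,-1,1,\ldots)\equiv-N(w)$, we get $\Lambda_1^\mp\equiv(-1)^{\lfloor(k-3)/2\rfloor}N(\nu_\infty^\pm(a,b),W^\pm)$. Now \eqref{tele} with $z=0$ gives the case $c=\infty$, because $\lfloor k/2\rfloor+\lfloor(k-3)/2\rfloor=k-2$. The case $c=0$ follows by (W3).
\end{proof}

Put $F_c=h_+^{-1}\nu_c^++h_-^{-1}\nu_c^--\mathrm{id}$. With $\zeta=\frac{a-1}{a(1-b)}$ and $\zeta'=ab\zeta$, this is
\[
F_\infty(a,b)=(\zeta,ab)+(\tfrac1\zeta,ab)-((1+s)a,b)\,,\qquad
F_0(a,b)=(\zeta',ab)+(\tfrac1{\zeta'},ab)-((1+s')a,b)\,.
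\]

\begin{Prop}[Four-term relation]\label{four}
\emph{(a)} At level $0$, $[F_c(a,b),W]\equiv0$.

\emph{(b)} At level $1$, for $4\le z\le m$,
\[
\phi_z(F_c(a,b),W)\equiv N(\nu_c^+(a,b),W')+N(\nu_c^-(a,b),W'')\,.
\]
Here $W',W''$ are combinations of suffixes, independent of $a,b,c$. Each of these suffixes has independent letters and begins with anharmonic images of $y_3,\ldots,y_{z-2}$.
\end{Prop}
\begin{proof}
Let $P$ be $x_1,\ldots,x_m$, with step $z$ marked by $\infty$ in case (b). Put $f(a,b)=\Lambda^+(x_0,P)\equiv(-1)^k\Lambda^-(x_0,P)$, viewed as a function of the first two letters. In case (a), $f(a,b)\equiv\pm[a,b,W]$ by Lemmas~\ref{ladder} and~\ref{few}.

Apply \eqref{Q} to $(c,P,B,x_0)$, where $B$ is a bottom in positions $k+1,\ldots,2k+1$ with $0$ in even positions. Deleting a variable gives a negligible term by \eqref{count}. Deleting an inner entry of $B$ gives equal neighbours. Deleting $c$ gives $-f(a,b)$.

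Deleting the last or the first entry of $B$ gives a ladder beginning with $\nu_c^+$ or $\nu_c^-$, with sign $-1$ or $(-1)^{k+1}$. Its first cell has $t_1=0$. If instead $t_1$ were $1$, comparison with \eqref{skel} for $\Lambda^\pm(x_0,P)$ would identify these two terms with $f(h_\pm^{-1}\nu_c^\pm(a,b))$. At level $0$ the value of $t$ is irrelevant, which proves (a).

At level $1$ the discrepancy is the coefficient of $t_1$. It has the form of the right side of (b), because the skeleta are paths up to cell $z-2$. The last term of \eqref{Q}, from deleting the mark at step $z$, is $\pm N(\nu_c^\pm(a,b),W^\pm)$, which has that form too. Finally, express $\phi_z$ through $\Lambda_z^+,\ldots,\Lambda_m^+$.
\end{proof}

The substitution $(a,b)\mapsto(1/b,1/a)$ inverts $\zeta$, $\zeta'$ and $ab$. So $\widetilde F_c(a,b)=\iota F_c(1/b,1/a)-F_c(a,b)$ satisfies
\begin{equation}\label{td}
\widetilde F_\infty+\widetilde F_0=(\theta a,b)-(\theta b,a)\,,\qquad
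\widetilde F_\infty-\widetilde F_0=(\delta a,b)+(\delta b,a)\,,
\end{equation}
where $\theta=2+s+s'$ and $\delta=s-s'$.

\subsection{Arcs}
A word is determined by its \emph{legs} $v_0=x_0$, $v_i=x_i-x_{i-1}$ and $v_{m+1}=-x_m$, which sum to $0$. We write $\phi=\phi(v_0\,|\,\mathbf v_1\cdots\mathbf v_m\,|\,v_{m+1})$ with $\mathbf v_i=(v_i,t_i)$, and put $\bar{\mathbf v}_i=(v_i,-t_i)$. For $n\ge1$, let
\[
L_n=\sum_i\partial_{t_i}^{\,n+1}\circ t_i\,.
\]
These operators describe the action of vector fields on products of $1$-forms, as studied by Feigin--Fuchs \cite{FF}.

\begin{Prop}[Relations in the legs]\label{arcs}
\emph{(a)} The operator $L_n$, summed over the letters of $\alpha$ only, sends $\phi(v_0\,|\,\alpha\shuffle\beta\,|\,v_{m+1})$ to a negligible polynomial. The word $\beta$ may be empty.

\emph{(b)} $\sum_{i=1}^{m+1}\phi\big(v_0\,|\,(\mathbf v_1\cdots\mathbf v_{i-1})\shuffle(\bar{\mathbf v}_{m+1}\cdots\bar{\mathbf v}_{i+1})\,|\,v_i\big)\equiv0$.
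\end{Prop}
\begin{proof}
Divide a list of $m+2$ variables into non-empty intervals, called \emph{arcs}. Repeat each variable $x$ exactly $n_x+1$ times, and insert $\infty$ between consecutive entries of the same arc. Let $T(A,B,\ldots)$ be the sum of the resulting walks with $2k+2$ entries, weighted by $\prod\tau_x^{n_x}$. Put $\partial_A=\sum_{x\in A}\partial/\partial\tau_x$.

\smallskip\noindent\texttt{Two arcs:} Let $A=(a_0,a_1,\ldots)$ and $B=(\ldots,b_1,b_0)$. There are $k$ entries $\infty$, so by Lemma~\ref{quad} none meets a diagonal. The quadrangulations are then lattice paths of edges $(a_i,b_l)$, starting at $(a_0,b_0)$. Their labels are the successive ratios of the differences $a_i-b_l$. The repetitions give the gap at $(a_i,b_l)$ the variable $\tau_{a_i}+\tau_{b_l}$. Hence $T(A,B)\equiv\phi(v_0\,|\,\alpha\shuffle\beta\,|\,v_{m+1})$, where $\alpha$ and $\beta$ have the letters $(a_i-a_{i-1},\tau_{a_{i-1}}-\tau_{a_i})$ and $(b_{l-1}-b_l,\tau_{b_{l-1}}-\tau_{b_l})$. Both $\partial_A$ and $\partial_B$ kill this.

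Part (b) is \eqref{Q} for a single arc, where only the deletions of $\infty$ between distinct variables contribute.

\smallskip\noindent\texttt{Four arcs:} We claim that $\partial_A\partial_BT\equiv0$ for adjacent arcs $A,B$. There are $k-1$ entries $\infty$, and by Lemma~\ref{few} we may assume that every cell contains one. So exactly one diagonal meets an $\infty$. It joins two opposite arcs, since a polygon cut off inside one arc has too many entries $\infty$. One of $A,B$, say $B$, is not among those two. The side of the diagonal containing $B$ is a two-arc walk, so its tree is a directed path. The operator $\partial_B$ inserts a vertex $1$ into this path in all places, which telescopes. This proves the claim.

\smallskip\noindent\texttt{Three arcs:} Write $A=XY$, take \eqref{Q} for the arcs $X,Y,B$, and apply $\partial_X^n\partial_Y$. Terms that lose a variable or have equal neighbours are negligible.

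Deleting an entry at the junction of $X$ and $Y$ gives $t_iT(A,B)$ in total, where $i$ is the corresponding letter of $\alpha$. On this term $\partial_X=-\partial_Y=\partial_{t_i}$. The other two junctions give terms killed by $\partial_X$ or $\partial_Y$. Deleting an $\infty$ from $B$ gives a term killed by $\partial_X\partial_Y$.

Now sum over all splittings $A=XY$. Each remaining term $T(X_1,X_2,X_3,B)$ occurs twice, with opposite signs. It is therefore acted on by
\[
(\partial_{X_1}+\partial_{X_2})^n\partial_{X_3}-\partial_{X_1}^n(\partial_{X_2}+\partial_{X_3})\ \in\ (\partial_{X_1}\partial_{X_2},\ \partial_{X_2}\partial_{X_3})\,,
\]
which kills it by the claim. What remains is (a).
\end{proof}

\section{The Zagier and Gangl formulae, modulo the Nielsen formulae}\label{s:zero}

In this section we work at level $0$.

\begin{Prop}[Six-fold symmetries]\label{zag}
Modulo $\NN_1$, the anharmonic group acts on each letter of a word by its sign.
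\end{Prop}
\begin{proof}
By Proposition~\ref{four}(a), (W3) and \eqref{td}, $[\theta a,b,W]\equiv[\theta b,a,W]$. Rooting a word at its $i$-th letter gives
\[
[y_1,\ldots,\theta y_i,\ldots,y_k]=(-1)^{i-1}[\theta y_i,(y_{i-1}\cdots y_1)\shuffle(y_{i+1}\cdots y_k)]\,.
\]
In the sum over $i$, the terms beginning with $(\theta y_i,y_{i+1})$ cancel those beginning with $(\theta y_{i+1},y_i)$. So the sum of the $k$ commuting operators $\theta$ annihilates all words. The eigenvalues of $\theta$ are non-negative, and its kernel is the sign representation.
\end{proof}

\begin{Prop}[Five-term relation]\label{gangl}
Modulo $\NN_1$, words satisfy the five-term relation in each letter.
\end{Prop}
\begin{proof}
By Proposition~\ref{zag}, we may root each $\TT_Q$ at the last side of the polygon, direct all arrows outwards, and read all cells in increasing order.

Consider the dissections of the $(2k+3)$-gon into one pentagon and $k-1$ quadrilaterals. Label the pentagon by the sum, over its vertices $i$, of $(-1)^i$ times the cross-ratio omitting $i$. We claim that the sum of these trees is the left side of \eqref{Q}. Each term cuts a triangle off the pentagon, and so gives a dissection into one triangle and $k$ quadrilaterals. If the triangle has three neighbouring cells, the three terms giving this dissection cancel by \eqref{arnold}. If it has two, the two terms cancel. The triangles with one neighbour give \eqref{Q}.

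Specialise to $(0,x_0,\infty,x_1,\ldots,\infty,x_k,1)$. Cells with a repeated vertex vanish, so no $\infty$ meets a diagonal. This leaves $k$ dissections, with pentagons $(0,x_{i-1},\infty,x_i,1)$. For $i\ge2$, the variable $x_0$ occurs only in the letter $x_1/x_0$, so the term is odd under $x_0\mapsto x_1^2/x_0$. Hence the term $i=1$ is odd too. Its other $k-1$ letters are independent of each other and of $x_0,x_1$.

Let $\Phi$ be the word whose first letter is the five-term combination of $(0,\infty,x_0,x_1,x_2)$, with fixed generic further letters. Write $a=x_1/x_0$ and $b=x_2/x_1$. We have shown that $\Phi$ is odd under $a\mapsto1/a$. Since $\Phi$ is alternating in the five points, it is also odd under $b\mapsto1/b$. Inverting both exchanges $0$ and $\infty$, which again changes the sign. Therefore $\Phi\equiv0$. The other positions follow by (W2).
\end{proof}

\section{Reduction when one argument equals 1}\label{s:one}

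We now work at level $1$, and prove that $\NN_1=\NN_2$. Lemma~\ref{ladder}(b) and Proposition~\ref{arcs}(a) give
\begin{equation}\label{two}
\sum_i(-1)^i\phi_i\equiv0\,,\qquad\sum_i\phi_i\equiv0\,.
\end{equation}
This settles $m=2$, so let $m\ge3$.

Extend coefficients to $\mathbb R$, and decompose each letter $y$ into eigenvectors of $\delta/\sqrt3$, with eigenvalues $d_y\in\{0,\pm1\}$. Call such a letter \emph{neutral} if $d_y=0$, and \emph{charged} otherwise. The neutral letters are the $\rho$-invariant ones. Both types span subspaces stable under the anharmonic group. Call a sequence \emph{even} or \emph{odd} according to its number of charged letters. Put
\[
S(a,b;W)=N(a,b,W)+N(b,a,W)\,.
\]

\subsection{A vanishing criterion}
As in \cite[\S5.3]{Ch}, we regard two letters as a configuration of five points, and play symmetries against each other.

\begin{Lem}[Five points]\label{five}
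Let $\mathcal W$ be the span of all even suffixes, or the span of all suffixes. Suppose that $S(a,b;W)\equiv0$ whenever $W\in\mathcal W$ and $a$ is charged. Then $N(a,b,W)\equiv0$ for all $a,b$ and all $W\in\mathcal W$.
\end{Lem}
\begin{proof}
Let $U$ be spanned by the functions $f(a,b)=\ell(N(a,b,W))$, for $W\in\mathcal W$ and linear forms $\ell$ killing $\NN_2$. Identify $(a,b)$ with $(x_0,x_1,x_2,p,q)=(1,a,ab,0,\infty)$. Then $\iota=(p\,q)$ and $\nu_\infty^-=(x_0\,x_1)(x_2\,p)$, so the cube of $\nu_0^+$ is $(x_0\,x_1)$. By (W3) and Proposition~\ref{sym}, $U$ is stable under permutations of the last three points. Applying that proposition three times shows that each $f$ is odd in the first two points.

Exchanging $a$ and $b$ is the permutation $(x_0\,x_2)(p\,q)$. A cyclic permutation of $x_1,p,q$ acts on each letter by a power of $\rho$, so it fixes $S$. On the orderings $(i,l,r,p,q)$ of a fixed configuration, write $\sgn\cdot f=g(r,p,q)$. We conclude that
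\begin{equation}\label{cyc}
g(r,p,q)+g(i,q,p)\ \text{ is invariant under cyclic permutations of }l,p,q\,.
\end{equation}

We use two elementary facts about a five-element set. First, a function on unordered pairs with zero sum on every triangle is zero. Second, if $A(i,x)+A(r,x)$ is independent of $x\ne i,r$ for all $i\ne r$, then $A(i,x)$ is independent of $x$.

Suppose $g$ is odd in $p,q$. Then \eqref{cyc} says that $g(r,p,q)-g(i,p,q)$ is $\sgn$ times a function of $\{i,r\}$. That function has zero sum on triangles, so $g=A(p,q)$. Now \eqref{cyc} also applies to $A(r,p)+A(r,q)$. By the second fact, the antisymmetric function $A$ depends only on its first argument, so it is zero.

Hence every $g$ is symmetric in its three arguments, and is a function of $\{i,l\}$. By \eqref{cyc} and the second fact, it is constant. So every $f\in U$ is alternating in the five points.

Write $f[1234]$ for the value at the pair with legs $u_1,u_2,u_3,u_4$. A cyclic shift of the legs, or their reversal, changes its sign. Proposition~\ref{sym} gives $f\circ\nu^+_\infty=f\circ\nu^+_0$, which reads
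\[
f[3241]+f[1243]+f[1234]=0\,.
\]
Exchanging $u_1$ and $u_2$ fixes the first term and negates the other two. So $f=0$.
\end{proof}

\subsection{Relations at a leaf}
Let $\KK$ be spanned by the elements $(\delta a,b)+(\delta b,a)$. It contains $(x,h)$ whenever $x$ is charged and $h$ is neutral. We also record a formal consequence of its shape.
\begin{itemize}
\item[$(*)$] If $\Omega(a,b;c)$ is symmetric in $a,b$ and vanishes on $(a,c)\in\KK$, then it vanishes whenever $a$ and $b$ are charged.
\end{itemize}
Indeed, $\Omega(\delta a,\delta b;c)$ is symmetric in $a,b$ and antisymmetric in $a,c$.

\begin{Lem}[Leaf relations]\label{leaf}
The following hold when the pair $(a,c)$ is replaced by an element of $\KK$.
\begin{itemize}
\item[(a)] $\phi(a,c,W;t)\equiv(t_1-t_3)\,N(a,c,W)$.
\item[(b)] $N(U,c,a\shuffle W)\equiv0$ if $U$ has length different from $1$, and $N(b,c,a\shuffle W)\equiv-N(a,c,b,W)$.
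\item[(c)] $S(a,b;c,W)\equiv0$.
\end{itemize}
\end{Lem}
\begin{proof}
By Proposition~\ref{sym}, the right side of Proposition~\ref{four}(b) is the same for both marks. So $\phi_z(F_\infty-F_0,W)\equiv0$ for $z\ge4$. By (W3) and \eqref{td}, these $\phi_z$ vanish on $\KK$. Now (a) follows from \eqref{two}.

For (b), root the tree at the leaf $a$ and apply (a). The vertex carrying the leaf $1$ then occurs in place $2$ if $U$ is empty, in a place ${\ge}3$ if $U=(b)$, and in a place ${\ge}4$ otherwise.

For (c), take the tree with leaves $a\to c$ and $b\to c$ and with the path $c\to W$. Give $a$ and $b$ the value $t=-1$, and give $(c,W)$ the values $1,-1,1,\ldots$. The tree equals $(a,b,c,W)+(b,a,c,W)$, so by \eqref{two} its value is $-2S(a,b;c,W)$. It also equals $-(a,c,b\shuffle W)$. Every term of this has $t_1=t_3=-1$, and so vanishes by (a).
\end{proof}

By (c) and $(*)$, we have $S(x,b;c,W)\equiv0$ for charged $x$, unless $b$ is neutral and $c$ is charged. So to apply Lemma~\ref{five}, we need only consider
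\begin{equation}\label{mixed}
S(x,h;z,W)\,,\qquad x,z\text{ charged},\ h\text{ neutral}.
\end{equation}

For $W=(w_1,w_2,\ldots)$ put $\lambda(W)=d_{w_1}-d_{w_2}+\cdots$. This integer has the parity of $W$. If $U$ has length at least $2$, then
\begin{equation}\label{shuf}
d_x\,N(U,x\shuffle W)\equiv(d_x-\lambda(W))\,N(U,x,W)\,.
\end{equation}
This follows by induction on the length of $W=(w_1,W')$, since Lemma~\ref{leaf}(b) gives $d_xN(U,w_1,x\shuffle W')\equiv-d_{w_1}N(U,x,w_1\shuffle W')$.

\begin{Lem}[Even suffixes]\label{even}
$N(a,b,W)\equiv0$ if $W$ is even. The same holds if $W=(W_1,h,W_2)$ with $h$ neutral, and $W_1$ is even or $W_2$ is odd.
\end{Lem}
\begin{proof}
In \eqref{mixed}, let $\lambda=\lambda(W)$ be odd, and abbreviate $N(x,h,z,W)$ to $n(xhz)$. Lemma~\ref{leaf}(b) for $(x,h)\in\KK$, with $U=(z)$ and with $U$ empty, combines with \eqref{shuf} to give
\[
d_x\,n(xhz)+(d_x-\lambda)\,n(zhx)\equiv0\,,\qquad d_x\,n(hxz)+(d_x-\lambda)\,n(hzx)\equiv0\,.
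\]
Each equation, together with its image under $x\leftrightarrow z$, has determinant $\lambda(d_x+d_z-\lambda)$. This is odd, so \eqref{mixed} vanishes. Lemma~\ref{five} now gives the first claim.

If $W_2$ is odd, use \eqref{shuf} with $x=h$. If $W_1$ and $W_2$ are both even, use the first claim.
\end{proof}

\begin{Lem}[Charged letters come first]\label{order}
$N(a,b,W)\equiv0$ if a neutral letter precedes a charged letter in $W$.
\end{Lem}
\begin{proof}
Take a counterexample whose last charged letter $x$ is as far right as possible. Let $h$ be the last neutral letter before $x$. By Lemma~\ref{even}, the number of charged letters after $h$ is even. So the word is $(U,y,x,V)$, where $y$ is charged, $V$ is neutral, and $U$ ends with $h$ followed by an even number of charged letters. By maximality,
\[
N(U,y,x,V)\equiv\Omega(x,y):=N(U,(y\,x)\shuffle V)\,.
\]
Lemma~\ref{leaf}(b) and $(*)$ give $N(U,x\shuffle y\shuffle V)\equiv0$. Thus $\Omega$ is antisymmetric on charged letters.

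Rooted at $x$, the tree $\Omega(x,y)$ is a combination of terms $\phi_z(x,y,W_1,h,W_2)$. In each, $W_1$ is even and $z$ lies at least two places after $h$. For such terms, the right side of Proposition~\ref{four}(b) vanishes by Lemma~\ref{even}. So (W3) and \eqref{td} give $\Omega(\theta x,y)\equiv\Omega(\theta y,x)\equiv-\Omega(x,\theta y)$. The eigenvalues of $\theta$ on charged letters are positive, so $\Omega(x,y)\equiv0$, a contradiction.
\end{proof}

\begin{Thm}[One argument equal to $1$]\label{one}
For every $k\ge3$, we have $\NN_1=\NN_2$.
\end{Thm}
\begin{proof}
By \eqref{front} and Lemma~\ref{five}, it suffices to show that \eqref{mixed} vanishes. By the last two lemmas, we may assume that $(z,W)=(z_1,\ldots,z_n,V)$, where $n$ is odd, the $z_i$ are charged and $V$ is neutral. Rooting $\phi_i$ at $y_i$ turns the first relation of \eqref{two} into
\[
\sum_iS\big(y_i,y_{i+1};(y_{i-1}\cdots y_1)\shuffle(y_{i+2}\cdots y_m)\big)\equiv0\,.
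\]
Apply this to $(z_n,\ldots,z_1,x,h,V)$. Every adjacent pair other than $(x,h)$ leaves an even suffix, and so contributes nothing. For $(x,h)$, Lemma~\ref{order} leaves only $S(x,h;z_1,\ldots,z_n,V)$, which therefore vanishes.
\end{proof}

\section{Reduction when several arguments equal 1}\label{s:many}

We now work at a level $j\ge2$, with $k\le8$. After applying a linear form that kills $\NN_{j+1}$, we may treat the coefficients of $\phi$ as numbers.

\subsection{Blocks of legs}
Fix legs $v_0,\ldots,v_{m+1}$. Let $\mathcal A$ be the free algebra on symbols $v_i^{(d)}$, where $v^{(d)}$ stands for the leg $v$ with the monomial $t^d$. Summing $\phi$ over all orderings of the legs gives an element $\Psi\in\mathcal A$. The $L_n$ act as derivations of $\mathcal A$. Give $\mathcal A$ the coproduct $\Delta$ with primitive generators, and the anti-involution with $(v^{(d)})^*=(-1)^dv^{(d)}$. By (W2) and (W3), $\Psi^*=-\Psi$. So each statement about $\Psi$ has a \emph{mirror image}.

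The elements $u$ with $(L_n\otimes1)\Delta u=0$ for all $n$ form a Hopf subalgebra. By the Milnor--Moore theorem, it is the enveloping algebra of the Lie elements killed by all $L_n$. This Lie algebra is free by the Shirshov--Witt theorem \cite[Chapter 2]{Re}. Choose multihomogeneous free generators. They are the \emph{plain} letters $v^{(0)}$, and further generators of positive degree, which we call \emph{blocks}. A block $X$ with $l$ legs and degree $d$ has $X^*=(-1)^{l-1+d}X$. We call a generator \emph{symmetric} or \emph{skew} according to its sign under $*$.

By Proposition~\ref{arcs}(a), $\Psi$ is a combination of monomials in these generators which begin and end with a plain letter. Write $\Psi(w_0,\ldots,w_n,v)$ for the coefficients. Put $a\cdot w=aw+w^*a$ for Lie elements $w$; this is a right action of the free Lie algebra. The mirror image of Proposition~\ref{arcs}(b) says that, for each last letter $v$,
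\begin{equation}\label{jordan}
\sum\Psi(w_0,\ldots,w_n,v)\,\big((w_0\cdot w_1)\cdots\big)\cdot w_n=0\,.
\end{equation}
By freeness, this holds separately for each set of generators $\{w_0,\ldots,w_n\}$.

\begin{Lem}[Small blocks]\label{small}
There is no block with one leg. In each ordering of its legs, a block with two legs is a multiple of $t_1-t_2$. A block with three legs and degree $3$ is a multiple of $(t_1-t_2)(t_1-t_3)(t_2-t_3)$.
\end{Lem}
\begin{proof}
The polynomial $P$ in question is killed by all $L_n$, which excludes one leg.

For two legs, $L_2-\partial_2L_1=(\partial_1-\partial_2)\partial_1^2t_1$. So $\partial_1^2(t_1P)=-\partial_2^2(t_2P)$ is a polynomial in $t_1+t_2$. Hence there is a constant $\kappa$ such that the coefficient of $t_1^at_2^b/a!b!$ in $P$ is $\kappa/(a+1)$ if $a\ge1$, and $-\kappa/(b+1)$ if $b\ge1$. This forces degree $1$.

For three legs, put $A_i=\partial_i^3P$, $B_{il}=\partial_i^2\partial_lP$ and $E=\partial_1\partial_2\partial_3P$. The equations are
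\[
\sum_iA_i=0\,,\quad4A_i+3\sum_{l\ne i}B_{li}=0\,,\quad4A_i+2\sum_{l\ne i}B_{il}=0\,,\quad3B_{il}+3B_{li}+2E=0\,.
\]
Summing gives $E=0$. Then $A_i=0$, and $B$ is antisymmetric with zero row sums.
\end{proof}

\begin{Lem}[Short monomials]\label{short}
\begin{itemize}
\item[(a)] Every monomial of $\Psi$ has at least three plain letters.
\item[(b)] Suppose all generators of a monomial are symmetric. Length $4$ does not occur. In length $5$ or $6$, fix the generators after the fourth place, and the set of the first four. Then $\Psi(a,b,c,d,\ldots)+\Psi(b,a,c,d,\ldots)=g(c)$ depends only on $c$, and the four values of $g$ sum to $0$.
\item[(c)] Suppose the length is $4$ or $5$, with exactly one skew generator $X$. Then
\[
\Psi(a,X,b,\ldots)=-\Psi(a,b,X,\ldots)-\Psi(b,a,X,\ldots)\,,\qquad\Psi(a,b,c,X,v)=-\Psi(b,a,c,X,v)\,.
\]
\end{itemize}
\end{Lem}
\begin{proof}
(a) If $w_0$ is the only plain letter among the $w_i$, take the words of \eqref{jordan} that begin with it.

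(b) Write \eqref{jordan} as $\sum_w(R_ww+wR_w)=0$. If the words have odd length, then $1+(\text{cyclic rotation})$ is invertible, so every $R_w=0$. In length $4$, this makes $\Psi$ antisymmetric in its first two places. No block is first, so none is second, and by the mirror image none is third.

In length $6$, the same argument reduces us to four letters. Let $Z(ab;c,d)$ be the sum in the statement, and put $r(b,d)=Z(ab;c,d)+Z(bc;a,d)$. The coefficient of $abcd$ gives $r(b,d)=-r(c,a)$. So $r$ is symmetric, and changes sign on passing to the complementary pair. Hence
\[
2Z(ab;c,d)=r(a,d)+r(b,d)-r(c,d)=-r(c,a)-r(c,b)-r(c,d)\,,
\]
which gives both assertions.

(c) In length $4$, take the coefficient of $Xab$. In length $5$, put $n(abc)=\Psi(a,X,b,c,v)$. Let $M_c$ and $M'_c$ be the sums of $\Psi(a,b,X,c,v)$ and of $\Psi(a,b,c,X,v)$ over both orders of $a,b$. The coefficients of $Xabc$ and $aXbc$ give
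\[
n(abc)=-M_c-M'_c-M'_a\,,\qquad n(abc)-n(bac)-n(bca)=M_a\,.
\]
Substituting the first into the second gives $M'_b=0$.
\end{proof}

\subsection{The remaining levels}

\begin{Thm}[Several arguments equal to $1$]\label{many}
For $k\le8$ and $j\ge2$, we have $\NN_j=\NN_{j+1}$.
\end{Thm}
\begin{proof}
By Lemma~\ref{short}(a), the blocks of a monomial contain at most $m-1$ legs in total. By Lemma~\ref{short}(b), a single block with $m-1$ legs is skew. With Lemma~\ref{small}, this leaves only $j=3$ with $m\in\{4,5\}$, and $j=2$ with $m\in\{5,6\}$.

\smallskip\noindent\texttt{Case $j=3$:} Only single blocks with three legs occur. So the part of $\phi$ involving $t_1$ is that of $\kappa(t_1-t_2)(t_1-t_3)(t_2-t_3)$. Apply Lemma~\ref{ladder}(b) to $(1,1,y_1,\ldots,y_m)$. It says that the coefficients of $\tau_0^3,\tau_0^2\tau_1,\tau_0^2\tau_3,\ldots$ sum to $0$. This gives $2\kappa=0$, and \eqref{front} applies.

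\smallskip\noindent\texttt{Case $j=2$:} Write $\phi=\sum_{i\le l}b_{il}t_it_l$. We remove the coefficients in decreasing order of $l-i$.

\smallskip\noindent\emph{Monomials with two blocks.} Suppose the blocks are $Y$ with two legs and $X$ with three. Then $X$ is skew and the length is $5$. No monomial begins with $Y$, so Lemma~\ref{short}(c) kills $(a,X,Y,b,v)$, $(a,Y,X,b,v)$ and $(a,Y,b,X,v)$. These and their mirror images are all the possibilities.

So let $X,Y$ both have two legs. Apply Lemma~\ref{short}(b) with first four generators $a,b,X,Y$. No block is first, so $g(a)=g(b)=0$. Thus $(a,X,b,Y,\ldots)$ and its mirror image do not occur. Moreover, $\Psi(a,X,Y,b,\ldots)$ is antisymmetric in $X,Y$, and satisfies the first identity of Lemma~\ref{short}(c) with $X,Y$ in place of $X$.

For $m=6$, apply Lemma~\ref{short}(b) also with first four generators $a,b,c,X$. We have just seen that $g(X)=0$. So
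\begin{equation}\label{far}
g(c)=\Psi(a,X,c,b,Y,v)=\Psi(a,b,c,X,Y,v)+\Psi(b,a,c,X,Y,v)\,,\qquad g(a)+g(b)+g(c)=0\,.
\end{equation}
Up to normalisation, $g(c)$ is $b_{16}$. Hence $b_{16}$ is symmetric in $v_0,v_4$, and in the two legs $v_1,v_2$ of $X$.

Apply Lemma~\ref{ladder}(a), with the sign $+$, to $[1,y_1,\ldots,y_6,1]=-b_{16}$. By Lemma~\ref{few}, \eqref{skel} and Lemma~\ref{ladder}(b), only the ladder with both end steps marked survives. Its terms are values of $\phi$ at $\pm(0,-1,1,-1,1,0)$. These equal $-b_{16}$, since $\phi$ vanishes at $\eta$, $\eta_1$ and $\eta_6$. Therefore $b_{16}(a,b,W)=b_{16}(\nu_\infty^-(a,b),W')$, with $W'$ independent of $a,b$.

The map $\nu^-_\infty$ exchanges the legs $v_0$ and $v_2$. So $b_{16}$ is also symmetric in $v_0,v_1$. Thus, for fixed $v_5,v_6,v_7$, it depends only on which of the other five legs is $v_3$. Any three of these five values sum to $0$, so all vanish, and \eqref{far} is zero.

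It follows that $b_{il}=0$ for $l-i\ge4$. Moreover, $b_{i,i+3}$ comes from a block with four legs or from an adjacent pair $X,Y$. In both cases it is odd under reversal of the four legs, and it obeys Lemma~\ref{short}(c).

\smallskip\noindent\emph{Distance three.} Put $B_d=\sum_ib_{i,i+d}$. The equations $L_2\phi=0$, $L_1^2\phi=0$, $\phi(\eta)=0$ and $\sum_z\phi(\eta_z)=0$ give
\[
B_0=0\,,\qquad B_1+B_2+B_3=0\,,\qquad B_1-B_2+B_3=0\,,\qquad B_1-2B_2+3B_3=0\,.
\]
So $B_3=0$. Fix the legs after $v_5$, and write $b_{14}=K(v_1v_2v_3v_4)$; it is independent of the order of the other two legs $v_0,v_5$. Symmetrising $B_3=0$ in $v_0,v_1$ gives
\[
K(abcy)=\sum_{x\ne a,b,c,y}K(xabc)\,.
\]
Put $\Sigma(abc)=\sum_xK(xabc)$. Summing over $y$ and reversing gives $-\Sigma(cba)=2\Sigma(abc)$, so $\Sigma=0$. Hence $K$ is odd under cyclic shifts, as well as under reversal.

So $K(abcd)=\kappa(P,Q)$ is an antisymmetric function of the pairs $P=\{a,c\}$ and $Q=\{b,d\}$. If $R$ is the remaining pair of legs, then $\Sigma=0$ gives $\kappa(P,Q)=\kappa(R,Q)$. A function of $(P,Q,R)$ that is odd under one transposition and even under another is zero. Thus $b_{14}=0$.

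\smallskip\noindent\emph{The last coefficients.} The coefficient of $t_1$ in $L_1\phi$ gives $3b_{11}+b_{12}+b_{13}=0$. The equation $\phi(\eta)=\phi(\eta_1)$ gives $b_{11}-b_{12}+b_{13}=0$. So $b_{12}=-b_{11}$ and $b_{13}=-2b_{11}$.

Write $b_{11}=f(v_1v_2v_3)$, with the other legs fixed. Take Proposition~\ref{arcs}(a) with $\alpha=(x)$ and $\beta=(y,z,\ldots)$. The coefficient of $t_xt_y$ in the shuffle must vanish, so
\[
f(xyz)+f(yxz)+2f(yzx)=0\,.
\]
Exchanging $x$ and $y$ shows that $f$ depends only on its middle argument, and the equation then forces $f=0$. Hence $\partial\phi/\partial t_1=0$, and \eqref{front} applies.
\end{proof}

\section{Conclusion: the Depth Conjecture up to weight 16}\label{s:end}

\begin{proof}[Proof of Theorems~\ref{thm:all} and~\ref{thm:16}, and of Corollary~\ref{cor}]
The case $k=2$ is \cite{Ga}, so let $k\ge3$. Let $R$ be a generic Nielsen, Zagier or five-term combination of words. By Propositions~\ref{zag} and~\ref{gangl} and Theorem~\ref{one}, $R\in\NN_2$. So, modulo $\DD_{k-1}$, it is a constant plus a combination of words with at least two letters $1$. For $k\le8$, Theorem~\ref{many} removes these words.

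Send one of the free letters of $R$ to $0$, and the other variables to rational numbers. By (W4), $R$ vanishes. So the constant is itself a combination of such words modulo $\DD_{k-1}$, and for $k\le8$ it lies in $\DD_{k-1}$. Now extend scalars to $F$, and specialise the variables one at a time. This proves Theorem~\ref{thm:16}.

For general $k$, let $J\subset\gr^\DD_k\LL_{2k}(F)$ be spanned by the words with at least two letters $1$. It is killed by $\overline\Delta{}^{[k-1]}$. The five-term relations generate all relations in $\mathcal B_2(F)$ \cite[Proposition 2.4]{MR}. So, by (W2) and the above,
\[
\Li^\LL_2(y_1)\otimes\cdots\otimes\Li^\LL_2(y_k)\longmapsto[y_1,\ldots,y_k]
\]
defines a map $\CoLie_k(\mathcal B_2(F))\to\gr^\DD_k\LL_{2k}(F)/J$. It is surjective, since quadrangular polylogarithms span $\LL_{2k}(F)$ \cite{Ru}. Its composite with $\overline\Delta{}^{[k-1]}$ is the identity up to sign \cite[\S2.4]{Ch}. Hence the kernel of $\overline\Delta{}^{[k-1]}$ is $J$, which proves Theorem~\ref{thm:all}. For $k\le8$ we have $J=0$, which gives the corollary.
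\end{proof}

\end{document}
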